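# Perfect matchings with a prescribed label in a fixed group

Claude

*Autonomous unpublished manuscript*

## Abstract

We study perfect matchings in graphs whose edges are labeled by elements of a finite abelian group. The task is to find a perfect matching whose labels add up to a given element. A randomized polynomial-time algorithm has been known since the 1980s, but in general graphs a deterministic one was known only for the group of order two. We give a deterministic polynomial-time algorithm for every fixed group. In particular, for every fixed $q$ one can find a perfect matching with a prescribed number of red edges modulo $q$. Our approach resembles the pruning idea that Bateni, Hajiaghayi, Immorlica and Mahini used to compute the nucleolus of network bargaining games: in an exponentially large family of vectors, those far from a reference solution are linear combinations of those near it. We prove such a statement for the coefficients of a fixed number of Pfaffians, expanded around an efficiently computable point. It also gives a deterministic polynomial-time identity test for sums of any fixed number of read-once determinants, where two summands was the previous limit.

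## 1 Introduction

A matching is often chosen subject to a count. A market may have to pair up all its agents while signing a given number of contracts of a particular kind. If we color those contracts red, we get the *exact matching* problem of Papadimitriou and Yannakakis [19]. Mulmuley, Vazirani and Vazirani [16] solved it in randomized polynomial time, and it has since been a standard test case for derandomization.

Randomness has been hard to remove even when the count is prescribed only modulo a constant. More generally, fix a finite abelian group $\Gamma$, label the edges by its elements, and ask for a perfect matching with a given label sum. For $\Gamma=\mathbb Z_2$ there is a deterministic polynomial-time algorithm [8]. For larger groups, starting with $\mathbb Z_3$, the question has remained open in general graphs; see the recent account in [11].

Our approach has a parallel in network bargaining. Bateni, Hajiaghayi, Immorlica and Mahini [4, Section 5] compute the nucleolus of a bipartite bargaining game from linear programs with one constraint per coalition. They fix an optimal set of contracts and show that a coalition many exchanges away from it has an excess determined linearly by the excesses of closer coalitions. Polynomially many constraints therefore suffice. Our problem also has exponentially many linear conditions, one for each monomial of a generating polynomial. We show that they can also be pruned, once the reference solution is replaced by a suitable fractional point.

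**Our Results.** For every fixed $\Gamma$, we find a perfect matching with a prescribed label, or report that none exists, in deterministic polynomial time. The graph is arbitrary.

The matchings with a given label are the monomials of a linear combination of $|\Gamma|$ Pfaffians. Our main technical result concerns any linear combination of $m$ Pfaffians in which each variable has a coefficient matrix of rank at most two. Suppose that, at a reference point, all small blocks of each inverse matrix have their generic rank. We prove that a nonzero combination is then nonzero at a point that differs from the reference point in a number of coordinates bounded in terms of $m$ alone. The condition concerns each Pfaffian separately, so known algorithms can enforce it. The same theorem yields an identity test for sums of a fixed number of read-once determinants.

The bound comes from Ramsey's theorem and compactness, and we give no explicit estimate for it. Our algorithm therefore does not solve exact matching, where the group grows with the graph. It also does not minimize a weight subject to the label constraint.

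**Related work.** The closest results on matchings concern parity. El Maalouly, Steiner and Wulf [8] treat general graphs using Lovász's theory of the matching lattice [14]. The bipartite case also follows from bimodular integer programming [3]. Deterministic algorithms are also known for avoiding one forbidden label; see [11]. Goel [11] gives a deterministic subexponential algorithm for exact matching. A preprint of Du [7] claims a polynomial one for bipartite graphs, which we do not use. Randomized algorithms for constant-size groups appear as subroutines in work on binary matroids [10] and on congruency-constrained integer programs [18].

On the algebraic side, Chatterjee, Ghosh, Gurjar and Raj [5] test sums of two read-once determinants in deterministic polynomial time. They also shift the variables to make an inverse matrix generic. Aravind et al. [2] show that, after a suitable shift, principal minors of order at most four determine the others. To our knowledge no polynomial-time test was known for three summands. Shifting a polynomial so that its low-degree coefficients span the rest is known as rank concentration [1, 9], and it has been applied to sums of oblivious branching programs [12]. The passage to order-homogeneous sequences in our proof is a standard device from model theory. Our pruning resembles that of [4]. The exchange identities used there have no direct counterpart for Pfaffians, and we use a dimension count.

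## 2 Preliminaries

An instance consists of a graph $G=(N,E)$ on $n$ vertices, labels $\psi:E\to\Gamma$, and a target $\gamma\in\Gamma$. The *label* of a matching $M$ is $\psi(M)=\sum_{e\in M}\psi(e)$. We may assume that $G$ is simple. Otherwise, replace each edge by a path of length three whose first edge carries the label and whose other edges have label zero.

All fields have characteristic zero. For a set $T$ we write $x^T=\prod_{e\in T}x_e$, and $\mathbf 1_T$ is its indicator vector. For subsets of an ordered set, $L<R$ means that all of $L$ precedes all of $R$.

### 2.1 Pencils

Let $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$.

**Definition 2.1.** A *pencil* over a field $\mathbb F$, with variables indexed by $E$, is a matrix
$$A(x)=A_0+\sum_{e\in E}x_eB_eJB_e^{\top},$$
where $A_0$ is skew-symmetric of even order and each $B_e$ has two columns. We write $P(x)=\operatorname{Pf}A(x)$. If $P\ne0$, we let $K(x)$ be the skew-symmetric matrix with $2\times2$ blocks
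$$K_{uv}(x)=B_u^\top A(x)^{-1}B_v\qquad(u,v\in E).$$

We write $K[L,R]$ for the submatrix with block rows $L$ and block columns $R$, and $K[T]=K[T,T]$. The polynomial $P$ has degree at most one in each variable.

Suppose $P(x)\ne0$, and let $\Delta(y)$ be block diagonal with blocks $y_eJ$. The usual formulas for low-rank updates give
$$P(x+y)^2=P(x)^2\det\bigl(I+\Delta(y)K(x)\bigr),\qquad K(x+y)=K(x)\bigl(I+\Delta(y)K(x)\bigr)^{-1}.\tag{1}$$
Expanding $\operatorname{Pf}(\Delta(y)^{-1}+K(x))$ and comparing constant terms gives
$$P(x+y)=P(x)\sum_{T\subseteq E}(-1)^{|T|}\,y^T\operatorname{Pf}K(x)[T].\tag{2}$$
In particular, let $K_{ee}=\kappa J$, and let primes denote values after $x_e$ is increased by $s$. Then
$$P'=(1-s\kappa)P,\qquad K'_{uv}=K_{uv}-\frac{s}{1-s\kappa}K_{ue}JK_{ev},\qquad K'_{ev}=\frac{K_{ev}}{1-s\kappa}.\tag{3}$$

### 2.2 A good reference point

Not every reference point allows pruning. Let $G$ be an even cycle whose two perfect matchings $M_0$ and $M_1$ have different labels. The generating polynomial for the label of $M_1$ is $\pm x^{M_1}$. It vanishes at every point that differs from $\mathbf 1_{M_0}$ in fewer than $n/2$ coordinates. Here the inverse of the Tutte matrix at $\mathbf 1_{M_0}$ has many zero entries that are nonzero at a typical point. The next definition excludes this behavior.

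**Definition 2.2.** A point $a$ is *$t$-generic* for a pencil if $P(a)\neq0$ and, for all $L,R\subseteq E$ of size at most $t$, the rank of $K(a)[L,R]$ equals the rank of $K(x)[L,R]$ over $\mathbb F(x)$.

Specializing variables cannot increase a rank. So if $a$ is $t$-generic, these ranks are also unchanged when we set $x_e=a_e$ for some of the variables and leave the others indeterminate. We use this observation repeatedly.

### 2.3 Results

Our main tool is the following pruning theorem, which is proved in Sections 4 and 5.

**Theorem 2.3.** *For every $m$ there is an integer $t=t(m)$ with the following property. Let $P_1,\dots,P_m$ be the Pfaffians of $m$ pencils in the same variables, and let $a$ be $t$-generic for each pencil. Let $\Phi_S\in\mathbb F^m$ list the coefficients of $(x-a)^S$ in $P_1,\dots,P_m$. Then every $\Phi_S$ is a linear combination of the vectors $\Phi_T$ with $|T|<t$.*

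It follows that a nonzero combination $g=\sum_j\lambda_jP_j$ has a monomial $(x-a)^T$ with $|T|<t$. If this monomial has least degree, its coefficient is $g(a+\mathbf 1_T)$. Hence
$$g\neq0\iff g(a+\mathbf 1_T)\ne0\ \text{ for some }T\text{ with }|T|<t.\tag{4}$$

Section 3.1 derives our main result from this test.

**Theorem 2.4.** *For every fixed finite abelian group $\Gamma$, there is a deterministic polynomial-time algorithm that, given $G$, $\psi$ and $\gamma$, finds a perfect matching with label $\gamma$ or reports that none exists.*

A *read-once determinant* is a polynomial $\det(M_0+\sum_e x_eM_e)$ in which every $M_e$ with $e\in E$ has rank at most one. The next theorem is proved in Section 3.2.

**Theorem 2.5.** *For every fixed $m$, one can decide in deterministic polynomial time whether a given linear combination of $m$ read-once determinants over $\mathbb Q$ is identically zero.*

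Section 3.3 returns to the matching game of network bargaining, as defined in [4, Section 4].

**Corollary 2.6.** *For every fixed $\Gamma$, one can decide in deterministic polynomial time whether a matching game with labeled edges has a stable outcome whose set of contracts has label $\gamma$.*

## 3 Finding a Labeled Matching

In this section we assume Theorem 2.3. The remaining task is to compute a generic point. This amounts to making polynomially many determinants nonzero at once, and the next lemma lets us handle them separately.

**Lemma 3.1.** *Suppose we are given polynomials $Q_1,\dots,Q_r$ of degree at most $d$ that can be evaluated in polynomial time. Suppose we are also given, for each $Q_i$, a $0/1$ point where it is nonzero. Then we can find an integer point where all of them are nonzero, in time polynomial in $r$, $d$ and the input size.*

**Proof.** Suppose $a$ works for $Q_1,\dots,Q_{i-1}$, and let $b$ be the point given for $Q_i$. On the line $(1-s)a+sb$, each of $Q_1,\dots,Q_i$ is a nonzero polynomial in $s$ of degree at most $d$. So some $s\in\{0,\dots,id\}$ works for all of them. Each step adds $O(\log(rd))$ bits to the coordinates. □

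### 3.1 General graphs

Order the vertices. The *Tutte matrix* $A(x)$ has $A_{uv}=x_e=-A_{vu}$ for each edge $e=uv$ with $u<v$, and zeros elsewhere. It is the pencil with $A_0=0$ in which the columns of $B_e$ are the unit vectors of $u$ and $v$. Its Pfaffian is $\sum_M\pm x^M$, summed over the perfect matchings.

Cunningham and Geelen [6] give a deterministic polynomial-time algorithm that computes the rank, over $\mathbb Q(x)$, of any submatrix of a Tutte matrix.

**Lemma 3.2.** *Given a square submatrix $A[I,I']$ with nonzero determinant, we can find in polynomial time a set $E'\subseteq E$ such that the determinant becomes $\pm$ a monomial when the variables outside $E'$ are set to zero.*

**Proof.** Using [6], delete edges one at a time as long as the determinant stays nonzero. Let $E'$ be the remaining set. Every $x_e$ with $e\in E'$ divides the resulting determinant.

Choose a bijection $\pi:I\to I'$ that contributes to one of its monomials. The arcs $i\to\pi(i)$ use all edges of $E'$. They form disjoint paths from $I\setminus I'$ to $I'\setminus I$, and cycles in $I\cap I'$. These are the components of $(I\cup I',E')$, so the determinant factors over them.

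A path contributes a triangular determinant, which is $\pm$ a monomial. A cycle of length two contributes $x_e^2$. An odd cycle would contribute zero. A longer even cycle would contribute the square of a signed sum of two monomials with no common variable, which is divisible by no variable. So these last two cases do not occur. □

**Proof of Theorem 2.4.** We may assume that $G$ has a perfect matching. Let $m=|\Gamma|$ and $t=t(m)$. We compute in the fixed field $\mathbb Q(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity.

For each character $\chi$ of $\Gamma$, let $A_\chi$ be the Tutte matrix with $x_e$ replaced by $\chi(\psi(e))x_e$. This is a pencil, since the scalar can be absorbed into one column of $B_e$. Orthogonality of characters gives
$$g:=\sum_\chi\chi(\gamma)^{-1}\operatorname{Pf}A_\chi=m\sum_{M:\ \psi(M)=\gamma}\pm x^M .$$
So the required matching exists if and only if $g\neq0$.

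Up to scaling and repeating rows and columns, $K_\chi[L,R]$ is a submatrix of $A_\chi^{-1}$. By Jacobi's identity, each minor of $A_\chi^{-1}$ is $\pm$ a complementary minor of $A_\chi$ divided by $\det A_\chi$. Hence a point is $t$-generic for $A_\chi$ provided it makes nonzero every polynomial
$$\det A_\chi[N\setminus I,\,N\setminus I'],\qquad |I|=|I'|\le2t,$$
that is not identically zero.

There are $O(mn^{4t})$ such polynomials. Whether one is identically zero does not depend on $\chi$, and it is decided by [6]. If it is not, it is nonzero at the point $\mathbf 1_{E'}$ from Lemma 3.2. Lemma 3.1 now yields a point $a$ that is $t$-generic for all the $A_\chi$, and (4) decides whether $g\ne0$.

To find the matching, delete edges one at a time as long as the answer stays positive. □

### 3.2 Sums of determinants

Whether a single read-once determinant over $\mathbb Q$ is zero can be decided in deterministic polynomial time by linear matroid intersection [15, 17]. If it is nonzero, set variables to zero as long as it stays nonzero. What remains has degree at most one in each variable and is divisible by every remaining variable, so it is a monomial. This gives a $0/1$ point where the determinant is nonzero.

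**Proof of Theorem 2.5.** Discard the summands that are zero. Write each remaining matrix as $M(x)=M_0+\sum_ex_eu_ev_e^\top$. Then
$$\begin{pmatrix}0&M\\-M^\top&0\end{pmatrix}$$
is a pencil with Pfaffian $\pm\det M$, in which the columns of $B_e$ are $(u_e;0)$ and $(0;v_e)$.

Put $C_{eh}=v_e^\top M^{-1}u_h$. The rank of $K[L,R]$ is $\operatorname{rank}C[L,R]+\operatorname{rank}C[R,L]$. For $|L|=|R|$, the product $\det M\cdot\det C[L,R]$ is, up to sign, the determinant of $M$ bordered by the rows $v_e^\top$ for $e\in L$ and the columns $u_h$ for $h\in R$. This is again a read-once determinant.

Apply Lemma 3.1 to all the nonzero bordered determinants with $|L|=|R|\le t$, including the empty border, for all summands. The resulting point is $t$-generic for every pencil, and (4) applies. □

### 3.3 Stable outcomes with a prescribed label

**Proof of Corollary 2.6.** Let $w_{ij}$ be the surpluses, and let $p\geq0$ minimize $\sum_ip_i$ subject to $p_i+p_j\ge w_{ij}$ on every edge. By [4, Theorem 4.1 and Corollary 4.2], a stable outcome exists if and only if $\sum_ip_i$ equals the maximum weight of a matching. In that case the contract sets of stable outcomes are exactly the maximum-weight matchings. By complementary slackness, these are the matchings that use only tight edges and cover every $i$ with $p_i>0$.

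Take two copies of the graph of tight edges, and label the second copy with zeros. Join the two copies of $i$ by an edge of label zero whenever $p_i=0$. The labels of the perfect matchings of this graph are exactly the labels of those contract sets. Now apply Theorem 2.4. □

## 4 Classifying the Pencils

In this section and the next we prove Theorem 2.3 by contradiction. We first reduce a counterexample to a very regular form, in which every pencil is of one of three types. We then remove one of the types.

### 4.1 Uniform obstructions

**Definition 4.1.** An *obstruction of size $t$* consists of $m$ pencils on an ordered set $E$ of $t$ variables, together with scalars $\lambda_j$, such that the origin is $t$-generic for each pencil and
$$\sum_j\lambda_jP_j=x^E.$$

We can *restrict* an obstruction to a subset $E'$ by moving the other variables into the field and dividing each $\lambda_j$ by their product. By the observation after Definition 2.2, the result is an obstruction. The ranks of $K_j[L,R]$ for $L,R\subseteq E'$ do not change.

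Suppose Theorem 2.3 fails for some $m$, and translate $a$ to the origin. For every $t$ we get a nonzero combination $g$ all of whose monomials have degree at least $t$. Take a monomial $x^S$ of least degree and set the variables outside $S$ to zero. Then $g$ becomes a nonzero multiple of $x^S$. Moving all but $t$ of these variables into the field gives an obstruction of size $t$. We therefore assume from now on that there are obstructions of every size.

**Lemma 4.2.** *Consider a family of finite ordered sets of unbounded size. Suppose that for each $k$ their $k$-element subsets are colored from a finite palette depending only on $k$. Then there are colors $c_1,c_2,\dots$ with the following property. For every $\ell$, some member of the family has an $\ell$-element subset all of whose $k$-element subsets have color $c_k$, for every $k\le\ell$.*

**Proof.** By Ramsey's theorem, for every $\ell$ some sequence $(c_1,\dots,c_\ell)$ is realized in this way. A prefix of a realized sequence is realized. The claim follows from König's infinity lemma. □

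Color a set $W$ of variables by the table of ranks of $K_j[L,R]$ for all $j$ and all $L,R\subseteq W$, identifying $W$ with $\{1,\dots,|W|\}$ by its order. By Lemma 4.2 and restriction, there are obstructions of every size in which the rank of $K_j[L,R]$ depends only on $j$ and the relative order of the elements of $L$ and $R$. This dependence is the same in all of them. We call these obstructions *uniform*.

### 4.2 Three types

Let $\rho_j(a,b)$ be the rank of $K_j[L,R]$ in a uniform obstruction when $L<R$, $|L|=a$ and $|R|=b$. It is nondecreasing in each argument. By submodularity of rank, it is also concave in each argument.

The functions $a\mapsto\rho_j(a,\infty)$ and $b\mapsto\rho_j(\infty,b)$ are therefore concave, with increments in $\{0,1,2\}$. Call their eventual increments the *left slope* and the *right slope*. We call pencil $j$

1. *narrow* if one of its slopes is $0$;
2. *full* if both slopes are $2$;
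3. *thin* otherwise, in which case one of its slopes is $1$.

**Lemma 4.3.** *If pencil $j$ is narrow, then $\rho_j$ is bounded. If it is full, then $\rho_j(k,k)\ge2k-2$ for all $k$.*

**Proof.** The first claim is immediate. For a full pencil, concavity gives $\rho_j(a,\infty)=2a$ and $\rho_j(\infty,b)=2b$. So if $\rho_j(a,b)<2a$, then $\rho_j(a,b+1)>\rho_j(a,b)$, since otherwise concavity would keep the rank constant for all larger $b$. The same holds with the arguments exchanged.

We use induction on $k$. If $\rho_j(k,k)=2k$, then $\rho_j(k+1,k+1)\ge2(k+1)-2$. If $\rho_j(k,k)<2k$, then increasing the first argument raises the rank. The result is at most $2k<2(k+1)$, so increasing the second argument raises it again. Hence $\rho_j(k+1,k+1)\ge\rho_j(k,k)+2$. □

### 4.3 Removing the thin pencils

We show that a thin pencil can be made singular by giving nonzero, possibly infinite, values to a bounded number of variables. Such a substitution does not destroy the monomial $x^E$.

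To include infinite values, choose scalars $(\sigma_e,\tau_e)$ for $e$ in a set $U$. Define a linear map on polynomials of degree at most one in each variable by
$$\Lambda(x^S)=x^{S\setminus U}\prod_{e\in U\cap S}\sigma_e\prod_{e\in U\setminus S}\tau_e .$$
We call $\Lambda$ an *admissible evaluation on $U$* if every $\sigma_e$ is nonzero.

**Lemma 4.4.** *Let pencil $j$ have left slope $1$, and let $p\geq0$. There are integers $a$ and $b$ with the following property. Suppose the variables of a uniform obstruction are partitioned as $Q<U<R$ with $|Q|=p$, $|U|=a$ and $|R|\ge b$. Then there is an admissible evaluation $\Lambda$ on $U$ with $\Lambda P_j=0$. The mirror statement holds for right slope $1$.*

**Proof.** Let $\varphi(c)$ be the limit, as $|R|\to\infty$, of the rank of $K_j[Q\cup R,U']$, where $Q<U'<R$, $|Q|=p$ and $|U'|=c$. This function is concave and lies between $\rho_j(c,\infty)$ and $\rho_j(c,\infty)+2p$. So there is $c_0$ such that $\varphi(c+1)=\varphi(c)+1$ for all $c\ge c_0$. Put $a=2c_0+1$, and choose $b$ so that the limit is attained for all $c\le a$.

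Let $K=K_j(0)$. Let $Z$ be the space of vectors $\xi$ such that both $\xi$ and $K\xi$ vanish on the blocks outside $U$. It has dimension $2a-\varphi(a)$. For $e\in U$, consider the two linear maps $Z\to\mathbb F^2$ given by
$$\mathbf a_e(\xi)=\xi_e,\qquad \mathbf b_e(\xi)=J(K\xi)_e .$$
We will find $\xi\in Z$ for which each $\mathbf b_e(\xi)$ is a multiple of the nonzero vector $\mathbf a_e(\xi)$.

Let $D\subseteq U$ with $|D|\le c_0+1$. The subspace of $Z$ on which $\xi_e=0$ for all $e\in D$ has dimension $2(a-|D|)-\varphi(a-|D|)$, so its codimension is $|D|$. Taking $|D|=1$, we can write $\mathbf a_e=\alpha_e\mathbf p_e$, where $\alpha_e$ is a nonzero linear form and $\mathbf p_e\in\mathbb F^2$ is nonzero. Taking larger $D$, we see that any $c_0+1$ of the forms $\alpha_e$ are linearly independent.

Fix $e\in U$ and an indeterminate $y$. Put $\xi'=(I+\Delta(y\mathbf 1_e)K)\xi$. This is an invertible change of coordinates that only replace $\xi_e$ by $\mathbf a_e(\xi)+y\mathbf b_e(\xi)$. By (1), $K_j(y\mathbf 1_e)\xi'=K\xi$. So the kernel of $\mathbf a_e+y\mathbf b_e$ on $Z\otimes\mathbb F(y)$ corresponds to the kernel of $K_j(y\mathbf 1_e)[Q\cup R,\,U-e]$. By genericity the latter has dimension $2(a-1)-\varphi(a-1)=\dim Z-1$. Thus $\mathbf a_e+y\mathbf b_e$ has rank one.

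Put $\mu_e(\xi)=\det(\math f p_e,\mathbf b_e(\xi))$. Since $\mathbf a_e+y\mathbf b_e$ has rank one, the determinant of its values at any $\xi,\eta\in Z$ is zero. The coefficient of $y$ in this determinant gives $\alpha_e(\xi)\mu_e(\eta)=\alpha_e(\eta)\mu_e(\xi)$. Hence $\mu_e=c_e\alpha_e$ for a scalar $c_e$. Since $K$ is skew-symmetric,
$$0=-\xi^\top K\xi=\sum_{e\in U}\det(\mathbf a_e(\xi),\mathbf b_e(\xi))=\sum_{e\in U}c_e\,\alpha_e(\xi)^2\qquad(\xi\in Z).$$

Let $D_0=\{e:c_e\ne0\}$, and suppose it is nonempty. The image of $Z$ under $(\alpha_e)_{e\in D_0}$ is totally isotropic for a nondegenerate quadratic form, so its dimension is at most $|D_0|/2$. But its dimension is at least $\min(|D_0|,c_0+1)$, which exceeds $|D_0|/2$ because $|D_0|\le2c_0+1$. So all $c_e$ vanish, and $\mathbf b_e=\beta_e\mathbf p_e$ for linear forms $\beta_e$.

Choose $\xi\in Z$ with every $\alpha_e(\xi)\ne0$, and put $\sigma_e=\alpha_e(\xi)$ and $\tau_e=-\beta_e(\xi)$. Then
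$$\tau_e\xi_e+\sigma_eJ(K\xi)_e=0\quad(e\in U),\qquad \xi_e+x_eJ(K\xi)_e=0\quad(e\notin U).$$
Homogenizing (1) in the variables of $U$ shows that $(\Lambda P_j/P_j(0))^2$ is the determinant of this linear system in $\xi$. The system has a nonzero solution for all values of the remaining variables. Therefore $\Lambda P_j=0$. □

Give the thin pencils of left slope $1$ consecutive intervals, starting at the left end of the order. Choose the size of each by Lemma 4.4, with $p$ equal to the total size of the earlier intervals. Do the same for the other thin pencils, starting at the right end. Let $U$ be the union of these intervals and $V$ the set of remaining variables. The size of $U$ is fixed, while $V$ can be arbitrarily large.

Combining the evaluations gives an admissible evaluation $\Lambda$ on $U$ that annihilates every thin Pfaffian. Let $\mathcal J$ index the narrow and full pencils. Applying $\Lambda$ to the obstruction gives
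$$\sum_{j\in\mathcal J}\lambda_j\,\Lambda P_j=c\,x^V,\qquad c\ne0.\tag{5}$$

## 5 Pruning the Expansion

It remains to show that (5) is impossible when $V$ is large. We do not substitute the special values into the remaining pencils, since that could destroy their genericity. Instead we set $x_e=0$ for $e\in U$ and keep track of the rows and columns indexed by $U$.

The argument compares two ways of observing $q$ variables: with no other variable of $V$ set to zero, or with many zeros between them. Identity (5) forces each additional zero to destroy a degree of freedom. Genericity forces the row of a new observed variable to contribute no more freedom in the first situation than in the second. Together these facts make a nonnegative integer decrease forever.

### 5.1 Formulation in terms of dimension

For $T\subseteq V$, let $D(T)$ be the indexed family consisting of the functions $P_j$ and the entries of $K_j[U\cup T]$, for all $j\in\mathcal J$. These are rational functions defined at the origin.

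For $W\subseteq V$, the *slice $W$* is obtained by setting $x_e=0$ for $e\in U\cup W$ and leaving the other variables indeterminate. For subfamilies $\mathcal A,\mathcal B$ of $D(W)$, let $\operatorname{rk}_W(\mathcal A)$ be the transcendence degree over $\mathbb F$ of the functions in $\mathcal A$ on the slice $W$. Put
$$\operatorname{rk}_W(\mathcal A\mid\mathcal B)=\operatorname{rk}_W(\mathcal A\cup\mathcal B)-\operatorname{rk}_W(\mathcal B).$$
The function $\operatorname{rk}_W$ is a matroid rank function, so conditioning on more functions cannot increase a conditional rank.

We also use the Jacobian criterion, which holds in characteristic zero. Consider the derivations that are linear combinations of the partial derivatives on the slice, with coefficients in any field containing its rational functions. Then $\operatorname{rk}_W(\mathcal A\mid\mathcal B)$ is the dimension of the space of vectors $(\delta\phi)_{\phi\in\mathcal A}$, where $\delta$ ranges over those derivations that annihilate $\mathcal B$.

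**Lemma 5.1.** *Let $h\in V\setminus W$. Then $\operatorname{rk}_{W+h}(\mathcal A)\le\operatorname{rk}_W(\mathcal A)$ for every $\mathcal A\subseteq D(W)$. The inequality is strict for $\mathcal A=D(W)$.*

**Proof.** The polynomial relations among the functions of $\mathcal A$ on a slice form a prime ideal. Every relation on the slice $W$ still holds after setting $x_h=0$. This proves the inequality. For strictness, it suffices to find a relation that holds on the slice $W+h$ but not on the slice $W$.

Apply (2) at the generic point of the slice $W$, with $y$ supported on $U\cup W$. It shows that the coefficient of $x^W$ on the left of (5), as a polynomial in the variables of $V\setminus W$, is a polynomial over $\mathbb F$ in the members of $D(W)$. By (5) it equals $c\,x^{V\setminus W}$. This is nonzero on the slice $W$ and zero on the slice $W+h$. □

We now apply Lemma 4.2 again. Color $W\subseteq V$ by the function $\operatorname{rk}_W$ on subfamilies of $D(W)$, identifying $U$ and $W$ with initial segments of the integers by their orders. We obtain instances with arbitrarily long subsets $V_0\subseteq V$ such that, for $W\subseteq V_0$, the function $\operatorname{rk}_W$ depends only on $|W|$ under this identification. It is also the same in all these instances.

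From now on we choose all sets inside a sufficiently long $V_0$. The variables of $V\setminus V_0$ remain indeterminate. We may thus speak of $\operatorname{rk}_W$ for an ordered set $W$ of any size, and place its elements in $V_0$ wherever is convenient.

Let $T\subseteq W$ with $|T|=k$. The elements of $W\setminus T$ fall into $k+1$ gaps determined by $T$. The number $\operatorname{rk}_W(D(T))$ depends only on the sizes of these gaps, and by Lemma 5.1 it is nonincreasing in each. Let $r(k)$ be its minimum over all gap sizes. There is a nondecreasing function $z$ such that the minimum is attained whenever every gap has at least $z(k)$ elements. In that case we say that $T$ is *spread* in $W$.

Subsets of a spread set are spread. So if $F+h$ is spread in $W$ and $|F|=k$, then
$$\operatorname{rk}_W\bigl(D(F+h)\mid D(F)\bigr)=r(k+1)-r(k)=:\iota(k).\tag{6}$$

### 5.2 Counting degrees of freedom

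Write $K_{he}$ for the family of entries of the blocks $(K_j)_{he}$, $j\in\mathcal J$. By skew-symmetry it also determines $K_{eh}$. Define
$$\theta_W(e,h\mid F)=\operatorname{rk}_W\bigl(K_{he}\mid D(F+e)\cup D(F+h)\bigr).$$
Fix $w\geq1$ such that $\rho_j(w,w)$ is the maximum of $\rho_j$ for every narrow pencil $j$.

The next lemma is the heart of the proof. It places no restriction on the position of $e$, which may be adjacent to $h$.

**Lemma 5.2.** *Let $k\ge w$. Suppose $F+h$ is spread in $W-e$, where $e\in W\setminus(F+h)$, and $F$ has at least $k$ elements on each side of $h$. Then*
$$k\cdot\theta_W(e,h\mid F)\le\iota(k+w)+4m.$$

**Proof.** Assume $e<h$; the other case is symmetric. Shrinking $F$ cannot decrease $\theta_W(e,h\mid F)$. So we may assume that $F=F^-\cup F^+$, where $F^-<h<F^+$, $|F^-|=w$ and $|F^+|=k$. Write $\theta^*=\theta_W(e,h\mid F)$ and $W'=W-e$.

Place $W'$ in $V_0$ so that the gap formerly containing $e$ contains $k$ elements $e_1,\dots,e_k$ of $V_0$. Each $W'+e_i$ has the same order pattern as $W$. We will turn the freedom in each block $K_{he_i}$ into freedom in the row of $h$ on the slice $W'$. Primes denote functions on the slice $W'$, and all derivations have coefficients in the field of rational functions on that slice.

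Fix $i$, and let unprimed symbols denote functions on the slice $W'+e_i$. Let $\mathcal D_i$ be the space of derivations that involve only the variables of this smaller slice and annihilate $D(F+e_i)\cup D(F+h)$ there. By the Jacobian criterion, the vectors $\delta K_{he_i}$ with $\delta\in\mathcal D_i$ form a space of dimension $\theta^*$.

First, $\delta(K_j)_{he_i}=0$ for every narrow pencil $j$. Indeed, $F^-+e_i<F^++h$. By genericity, the matrices $K_j[F^-,F^+]$ and $K_j[F^-+e_i,\,F^++h]$ both have rank $\max\rho_j$ on this slice. Taking the Schur complement of a maximal nonsingular submatrix of the former expresses $(K_j)_{e_ih}$ as a rational function of members of $D(F+e_i)\cup D(F+h)$.

Second, formula (3), with $s=x_{e_i}$, expresses the primed functions through the unprimed ones. The primed members of $D(F)$ depend only on $x_{e_i}$ and $D(F+e_i)$, so every $\delta\in\mathcal D_i$ annihilates them. For $v\in F^+$, the same formula gives
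$$\delta(K'_j)_{hv}=-x_{e_i}\,\bigl(\delta(K_j)_{he_i}\bigr)\,J\,(K'_j)_{e_iv}.\tag{7}$$

Now choose $\delta_i\in\mathcal D_i$ for each $i$, and let $\delta=\sum_i\delta_i$. This derivation annihilates $D(F)$ on the slice $W'$. Let $M_j$ be the $2\times2k$ matrix whose $i$-th block is $-x_{e_i}(\delta_i(K_j)_{he_i})J$. By (7),
$$\delta K'_j[h,F^+]=M_j\cdot K'_j[\{e_1,\dots,e_k\},F^+].$$
The tuples $(M_j)_{j\in\mathcal J}$ obtained in this way form a space of dimension $k\theta^*$, and $M_j=0$ for narrow $j$.

For full $j$, we have $\{e_1,\dots,e_k\}<F^+$. By genericity and Lemma 4.3, the $2k\times2k$ matrix on the right has rank at least $2k-2$. So right multiplication by it has a kernel of dimension at most $4$ on $2\times2k$ matrices.

The derivations annihilating $D(F)$ therefore produce a space of dimension at least $k\theta^*-4m$ on $D(F+h)$. By (6) and the Jacobian criterion, this dimension is at most $\iota(k+w)$. □

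Define
$$\theta=\min_{k\ge w}\left\lfloor\frac{\iota(k+w)+4m}{k}\right\rfloor,$$
and let $k_0$ attain the minimum. Lemma 5.2 gives
$$\theta_W(e,h\mid F)\le\theta\tag{8}$$
whenever $F+h$ is spread in $W-e$ and $F$ has at least $k_0$ elements on each side of $h$.

**Lemma 5.3.** *There is $n_1\ge2k_0$ such that $\iota(n)=\iota(n_1)+\theta(n-n_1)$ for all $n\ge n_1$.*

**Proof.** Let $n\ge2k_0$. Choose a spread set $F+e+h$ in some $W$, where $|F|=n$ and $F$ has at least $k_0$ elements on each side of $h$. By (6), submodularity and (8),
$$\begin{aligned}\iota(n+1)&=\operatorname{rk}_W\bigl(D(F+e+h)\mid D(F+e)\bigr)\\&\le\operatorname{rk}_W\bigl(D(F+h)\mid D(F)\bigr)+\theta_W(e,h\mid F)\le\iota(n)+\theta.\end{aligned}$$
So the integer $\iota(n)-\theta n$ is nonincreasing for $n\ge2k_0$. The definition of $\theta$ gives $\iota(k+w)\ge\theta k-4m$ for all $k\ge w$, so this integer is bounded below. It is therefore eventually constant. □

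**Proof of Theorem 2.3.** Let $d(q)=\operatorname{rk}_W(D(W))$ for $|W|=q$. By the definition of $r$, we have $d(q)\ge r(q)$.

Let $|W|=q+1$ with $q$ sufficiently large. Choose $h\in W$ and $F\subseteq W-h$ so that $|F|=n_1$, at least $k_0$ elements of $F$ lie on each side of $h$, and every gap of $F+h$ in $W$ has more than $z(n_1+1)$ elements. Then $F+h$ is spread in $W$, and also in $W-e$ for every other $e\in W$.

The family $D(W)$ consists of $D(W-h)$, $D(F+h)$, and the blocks joining $h$ to the $q-n_1$ elements of $W\setminus(F+h)$. Submodularity, (6), (8) and Lemma 5.3 give
$$\operatorname{rk}_W\bigl(D(W)\mid D(W-h)\bigr)\le\iota(n_1)+\theta(q-n_1)=\iota(q).$$
By Lemma 5.1, $\operatorname{rk}_W(D(W-h))\le d(q)-1$. Adding the two bounds yields
$$d(q+1)\le d(q)-1+r(q+1)-r(q).$$
Thus the nonnegative integer $d(q)-r(q)$ decreases strictly at every sufficiently large $q$, which is impossible. Obstructions for $m$ pencils therefore have bounded size, and the theorem follows. □

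## References

[1] M. Agrawal, C. Saha and N. Saxena. Quasi-polynomial hitting-set for set-depth-Δ formulas. STOC 2013.

[2] A. Aravind, A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj and C. Saha. Learning read-once determinants and the principal minor assignment problem. Preprint, 2026.

[3] S. Artmann, R. Weismantel and R. Zenklusen. A strongly polynomial algorithm for bimodular integer linear programming. STOC 2017.

[4] M. Bateni, M. Hajiaghayi, N. Immorlica and H. Mahini. The cooperative game theory foundations of network bargaining games. ICALP 2010; full version on arXiv, 2010.

[5] A. Chatterjee, S. Ghosh, R. Gurjar and R. Raj. Characterizing and testing principal minor equivalence of matrices. STOC 2025.

[6] W. H. Cunningham and J. F. Geelen. The optimal path-matching problem. Combinatorica 17, 1997.

[7] Y. Du. Bipartite exact matching in P. arXiv:2604.01571, 2026.

[8] N. El Maalouly, R. Steiner and L. Wulf. Exact matching: correct parity and FPT parameterized by independence number. ISAAC 2023.

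[9] M. Forbes, R. Saptharishi and A. Shpilka. Hitting sets for multilinear read-once algebraic branching programs, in any order. STOC 2014.

[10] J. Geelen and R. Kapadia. Computing girth and cogirth in perturbed graphic matroids. Combinatorica 38, 2018.

[11] D. Goel. Deterministic exact matching in subexponential time. arXiv:2612.04427, 2026.

[12] R. Gurjar, A. Korwar, N. Saxena and T. Thierauf. Deterministic identity testing for sum of read-once oblivious arithmetic branching programs. Computational Complexity 26, 2017.

[13] L. Lovász and M. D. Plummer. *Matching Theory*. North-Holland, 1986.

[14] L. Lovász. Matching structure and the matching lattice. Journal of Combinatorial Theory, Series B 43, 1987.

[15] L. Lovász. Singular spaces of matrices and their application in combinatorics. Boletim da Sociedade Brasileira de Matemática 20, 1989.

[16] K. Mulmuley, U. V. Vazirani and V. V. Vazirani. Matching is as easy as matrix inversion. Combinatorica 7, 1987.

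[17] K. Murota. *Matrices and Matroids for Systems Analysis*. Springer, 2000.

[18] M. Nägele, R. Santiago and R. Zenklusen. Congruency-constrained TU problems beyond the bimodular case. SODA 2022.

[19] C. H. Papadimitriou and M. Yannakakis. The complexity of restricted spanning tree problems. Journal of the ACM 29, 1982.
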